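\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{setup}[thm]{Set-Up}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{problem}[thm]{Problem}

\newcommand\Oh{{\mathcal O}}
\newcommand\sA{{\mathcal A}}
\newcommand\sF{{\mathcal F}}
\newcommand\sP{{\mathcal P}}
\newcommand\sR{{\mathcal R}}
\newcommand\proj{{\mathbb P}}
\newcommand\C{{\mathbb C}}
\newcommand\Q{{\mathbb Q}}
\newcommand\Z{{\mathbb Z}}
\newcommand\exc{{\rm exc}}
\newcommand{\Alb}{\operatorname{Alb}}
\newcommand{\divi}{\operatorname{div}}
\newcommand{\vol}{\operatorname{vol}}

\title{Dominant maps of surfaces and the Severi inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

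\begin{document}
\maketitle

\begin{abstract}
Let $S\dashrightarrow T$ be a dominant rational map of degree $d$ between
minimal complex projective surfaces of nonnegative Kodaira dimension. We prove that
$K_S^2-4\chi(\Oh_S)\ge d(K_T^2-4\chi(\Oh_T))$, and we determine the cases of
equality when $S$ is of general type. For $T$ abelian this is the Severi inequality.

We then extend the Severi inequality, with its case of equality, to all
surfaces having a generically finite morphism to a manifold with nef cotangent
bundle. We also obtain $K_S^2\ge 4\chi(\Oh_S)+4d(q-3)$ when the Albanese map has
degree $d$ onto a surface of general type.
\end{abstract}

\section*{Introduction}

Let $S$ be a smooth complex projective surface with nef canonical bundle and put
\[\Delta(S)=K_S^2-4\chi(\Oh_S)=\tfrac13\bigl(2c_1^2(S)-c_2(S)\bigr).\]
The Severi inequality says that $\Delta(S)\ge0$ whenever the Albanese image of $S$
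is a surface. Since $\Delta$ vanishes on abelian surfaces, for $q(S)=2$ it can be
read as a comparison between the source and the target of the Albanese map.
Our main result is that such a comparison holds for every target which is not ruled.

\begin{thm}\label{main}
Let $S,T$ be smooth projective surfaces with nef canonical bundles and let
$\varphi\colon S\dashrightarrow T$ be a dominant rational map of degree $d$. Then
\[K_S^2-4\chi(\Oh_S)\ \ge\ d\,\bigl(K_T^2-4\chi(\Oh_T)\bigr).\]
If $S$ is of general type, equality holds exactly in the following cases:
\begin{enumerate}
\item $\varphi$ is an \'etale morphism;
\item $K_T$ is numerically trivial and $\varphi$ is a composite $S\to X\to T'\to T$,
where $T'\to T$ is \'etale, $X\to T'$ is a flat double cover with at most rational
double points, and $S\to X$ is the minimal resolution.
\end{enumerate}
\end{thm}

The second result allows targets of any dimension.

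\begin{thm}\label{nef}
Let $S$ be a minimal surface of general type and let $\alpha\colon S\to W$ be a morphism
to a smooth quasi-projective variety, generically finite of degree $d$ onto its image.
Assume that $\alpha^*\Omega^1_W$ is nef, and let $T$ be the smooth minimal model of
$\alpha(S)$. Then $K_T^2\ge6\chi(\Oh_T)$ and
\[K_S^2\ \ge\ 4\chi(\Oh_S)+2d\,\chi(\Oh_T)\ \ge\ 4\chi(\Oh_S).\]
Moreover $K_S^2=4\chi(\Oh_S)$ if and only if the canonical model of $S$ is a flat
double cover of an abelian or bielliptic surface.
\end{thm}

The choice $W=\Alb(S)$ gives back the Severi inequality and its case of equality.
But $W$ may also be simply connected, for instance one of the complete intersections
with ample cotangent bundle of \cite{BD}, \cite{Xie}. For the Albanese map itself,
Theorem~\ref{main} multiplies the known bounds by the degree:

\begin{cor}\label{albanese}
Let $S$ be a minimal surface of irregularity $q$ whose Albanese map has degree $d$
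onto a surface of general type. Then $K_S^2\ge4\chi(\Oh_S)+2d$ if $q=3$, and
\[K_S^2\ge 4\chi(\Oh_S)+4d(q-3)\qquad\hbox{if }q\ge4.\]
For every $q\ge4$ this bound is attained for infinitely many values of $d$.
\end{cor}

The inequality $\Delta\ge0$ was stated by Severi \cite{Se}, with a gap found by
Catanese \cite{Ca}, and was conjectured by Reid \cite{Re}. Manetti \cite{Ma} proved it
for $K_S$ ample and showed that equality then characterizes the double covers of
abelian surfaces. Pardini \cite{Pa} proved it in general by means of the multiplication
maps of $\Alb(S)$. Her method led to the general case of equality \cite{BPS}, \cite{LZ}
and to the inequality in higher dimension \cite{Ba}, \cite{Zh}.

Recently Du and Ling \cite{DL} obtained $K_S^2\ge6\chi(\Oh_S)+2q-6$ when the Albanese map
is birational onto its image. Du, Ling and L\"u \cite{DLL} then settled the two conjectures
of \cite[\S7]{Ma}, namely $\Delta\ge2$ for $q=3$ and $\Delta\ge4(q-3)$ for $q\ge4$,
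on which partial results were given in \cite{MP}, \cite{LZ}.
The closest predecessor of Theorem~\ref{main} known to us is \cite[Prop.~2.1]{DLL}: if
$S,T$ are of general type, $d\ge2$ and $K_S^2\ge\frac92\chi(\Oh_S)$, then
$\Delta(S)>\min\{4\chi(\Oh_T),\Delta(T)\}$. It is also noted there that for $d=2$
the inequality $\Delta(S)\ge2\Delta(T)$ follows from the formulas for double covers.

\medskip

Our targets may have no \'etale covers, so Pardini's method is not available. As in \cite{Ma},
the difficulty lies in the contracted curves. Suppose first that $\varphi$ is a finite
morphism with only folds and cusps, with ramification divisor $R$. The pairs of distinct
points with the same image form a surface $p\colon P\to S$, whose closure meets the diagonal
in a curve $C$, and
\[c_2(S)-d\,c_2(T)=K_S\cdot R+C^2 .\]
Since $C$ is effective and $p_*C=R$, the Hodge index theorem gives $C^2\le K_S\cdot R$,
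and the inequality of Theorem~\ref{main} follows.

When curves are contracted, Du and Ling show that the displayed equality survives as an
inequality, with $C$ replaced by its numerical pull-back $\widehat C$. This does not
suffice here, because $p_*\widehat C$ exceeds $R$ over every singular point of the Stein
factorization which is not a rational double point. We prove in Theorem~\ref{key} the stronger
statement that $\widehat C$ can be replaced by an effective divisor $A$ with $p_*A=R$.

The surface of pairs and the plan of the induction (project, deform, blow up) are taken
from \cite{DL}. What is new is the divisor $A$, which solves an extremal problem, and the
proof that the constraint $p_*A\le R$ can be kept through specializations (Section~2) and
blow-ups (Section~3). Theorems~\ref{main} and \ref{nef} are proved in Sections 4 and 5.
In Section~6 we show that the constant $4$ is optimal and that Theorem~\ref{main} has no
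analogue in higher dimension.

\subsection*{Notation and general set-up}

We work over $\C$. Pull-backs of divisor classes and bundles are often denoted by the same
letter, and $\equiv$ is numerical equivalence. For a rank 2 bundle $Q$ on a smooth surface,
$\proj(Q)$ is the bundle of rank one quotients. Its tautological class $\xi$ satisfies
$\xi^3=c_1^2(Q)-c_2(Q)$ and $\xi^2\cdot L=c_1(Q)\cdot L$.

On a normal projective surface, possibly disconnected, divisors are Weil divisors with real
coefficients. Pull-backs and intersection numbers are those of Mumford \cite{Mu}.
Besides the projection formula we use the following standard facts (cf.\ \cite{Sa}),
where $\omega$ is a birational morphism of such surfaces.
\begin{itemize}
\item The $\omega$-exceptional curves span a negative definite space. The pull-back
$\omega^*$ preserves effectivity, and $(\omega_*A)^2\ge A^2$.
\item (Negativity lemma.) If $\omega_*A\ge0$ and $A\cdot E\le0$ for all
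$\omega$-exceptional curves $E$, then $A\ge0$.
\item If $A$ is nef, then $h^0(\lfloor jA\rfloor)=\frac12A^2j^2+o(j^2)$.
\end{itemize}

\section{Preliminaries}

\begin{setup}\label{cover}
A {\em cover} is a finite surjective morphism $f\colon X\to Y$ of irreducible projective
surfaces, with $X$ normal and $Y$ smooth. We denote by $d$ its degree, by
$\pi\colon S\to X$ the minimal resolution, and by $R\sim K_S-K_Y$ the ramification divisor
of $f\pi$. We write
\[R=R_\exc+\sum_Dn_DD,\]
where $R_\exc$ is $\pi$-exceptional and $D$ runs over the other components.
As in \cite{DL} we put
\[M(f)=K_S\cdot R-c_2(S)+d\,c_2(Y).\]
\end{setup}

Let $P^\circ$ be the variety of ordered pairs $(x,x')$ of distinct points of an \'etale
fibre of $f$. Let $p\colon P\to S$ be the normalization of $S$ in $P^\circ$ with respect to
the first projection. It is finite of degree $d-1$, and $P$ may be disconnected. Since $f$ is
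finite, the second projection extends to a morphism $p_2\colon P\to X$. We call
\[\Theta=\{\pi p=p_2\}\subset P\]
the {\em diagonal locus}. A curve of $P$ is {\em exceptional} if it is contracted by $\pi p$.
Such a curve is also contracted by $p_2$, so it is either contained in $\Theta$ or disjoint
from $\Theta$.

Near a general point of $D$ we have $f(u,v)=(u,v^{n_D+1})$, and the branches of $P$ which meet
the diagonal are $u'=u$, $v'=\zeta v$, where $\zeta\ne1$ and $\zeta^{n_D+1}=1$. Hence the reduced
sum $C_D$ of the curves of $\Theta$ over $D$ satisfies $p_*C_D=n_DD$. The divisor
$C_f=\sum C_D$ consists of all the nonexceptional curves of $\Theta$, and the ideal of the
diagonal has order one along each of them.

Call a point $x\in X$ {\em special} if $X$ is singular at $x$ or $df_x=0$. There are finitely
many special points. At any other point $x$ there are coordinates with $f(u,v)=(u,g(u,v))$.
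The ideal of the diagonal on $P$ is then generated by $v'-v$, so that
\begin{equation}\label{cartier}
C_f=\divi(v'-v)\quad\hbox{near the points of $P$ over }(x,x).
\end{equation}

\begin{defn}\label{adm}
A divisor $A$ on $P$ is {\em admissible} if $A=C_f+A_\exc$, where $A_\exc$ is an effective
combination of exceptional curves contained in $\Theta$, and $p_*A\le R$.
\end{defn}

The admissible divisors form a compact rational polytope containing $C_f$, on which $A^2$ is a
strictly concave quadratic function. So $A^2$ has its maximum at a unique admissible divisor
$A_f$, and $A_f$ has rational coefficients. We define
\[\Psi(f)=M(f)+A_f^2.\]

\begin{lem}\label{push}
For every cover, $p_*A_f=R$.
\end{lem}

\begin{proof}
The divisor $G=R-p_*A_f$ is effective and $\pi$-exceptional. Let $E$ be a component of $G$ and
$C$ a curve of $P$ over $E$. If $C\subset\Theta$, then $A_f+\varepsilon C$ is admissible for
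small $\varepsilon>0$, and maximality gives $A_f\cdot C\le0$. Otherwise $C$ is disjoint from
$A_f$. Thus $p_*A_f\cdot E\le0$, and
\[G\cdot E\ge R\cdot E=K_S\cdot E\ge0\]
because the resolution is minimal. Hence $G^2\ge0$, which forces $G=0$.
\end{proof}

The next lemma is essentially \cite[Lemma 2.1]{DL}. We reproduce the argument, with the
additional term coming from $A_f$.

\begin{lem}\label{local}
Let $f\colon X\to Y$ be a cover.
\begin{enumerate}
\item If $X$ is smooth, then $\Psi(f)\ge0$.
\item If $h\colon Y\to\proj^2$ is a general linear projection for some projective embedding of
$Y$, then $\Psi(hf)=\Psi(f)$.
\end{enumerate}
\end{lem}

\begin{proof}
Blow up the diagonal of $S\times S$ and let ${\bf E}=\proj(\Omega^1_S)$ be the exceptional divisor,
so that ${\bf E}|_{\bf E}=-\xi$. The ideal of the inverse image of the diagonal of $Y$ is the product of
$\Oh(-{\bf E})$ and the ideal of a residual scheme $\Sigma$, locally defined by two equations.
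Outside ${\bf E}$ this scheme is $S\times_YS$ minus the diagonal, and $\Sigma\cap{\bf E}$ consists of the
tangent directions killed by $d(f\pi)$. It follows that $\Sigma$ has pure dimension 2 and
\[[\Sigma]=\Sigma_0+\sum_{i>0}m_i\Sigma_i .\]
Here $\Sigma_0$ is the closure of $P^\circ$, and each $\Sigma_i$ with $i>0$ lies over a pair of
singular points of $X$. By the residual intersection formula \cite[9.2]{Fu}, the class
$[\Sigma]$ restricts on ${\bf E}$ to $\xi^2-\xi\cdot K_Y+c_2(Y)$. Multiplying by $\xi$ we get
\[-{\bf E}^2\cdot[\Sigma]=K_S^2-c_2(S)-K_S\cdot K_Y+d\,c_2(Y)=M(f).\]

Let $\widehat C$ be the divisor on $P$ which differs from $C_f$ by exceptional curves and is
orthogonal to all of them. On a common resolution of $\Sigma_0$ and $P$, the pull-back of ${\bf E}$ is
$\widehat C+\Xi$, where $\Xi$ is supported on curves contracted in $X$. Therefore
\[\Psi(f)=-\Xi^2-\sum_{i>0}m_i\,{\bf E}^2\cdot\Sigma_i+(A_f-\widehat C)^2 .\]
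If $X$ is smooth only the first term is present, and it is nonnegative.

In general each of the three terms is a sum of contributions from points $(x,x)$. The
contribution of $(x,x)$ depends only on the analytic germ of $f$ at $x$. For the last term this
holds because the constraints of Definition~\ref{adm} and the function $(A-\widehat C)^2$ both split
over the singular points. By (\ref{cartier}), only special points contribute.

A general $h$ is \'etale at the images of the special points of $f$. Moreover $hf$ has no other
special points, since killing a given $r$-dimensional tangent space imposes $2r$ conditions on $h$,
while the locus where $df$ has rank $r=1,2$ has dimension at most $r$. This proves 2.
\end{proof}

\section{A semicontinuity property}

In this section we show that $\Psi$ cannot decrease under specialization. The constraint
$p_*A\le R$ passes to the limit because it can be expressed by norms of rational functions.

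\begin{prop}\label{semi}
Let $B$ be a smooth connected curve, $0\in B$, and let $X\times B\to\proj^2$ be a morphism which
restricts to a cover $f_t\colon X\to\proj^2$ for every $t\in B$. Then $\Psi(f_0)\ge\Psi(f_t)$ for
very general $t$.
\end{prop}

\begin{proof}
Write $P_t,R_t$ for the objects attached to $f_t$. The numerical class of $R_t$ and the number
$M(f_t)$ do not depend on $t$. So we must find an admissible divisor $A$ on $P_0$ with
$A^2\ge A_{f_t}^2$.

\smallskip\noindent{\em Step 1: the family.}
Construct the variety of pairs for $X\times B\to\proj^2\times B$. This gives a normal threefold
$\sP$ with a finite morphism $p\colon\sP\to S\times B$, \'etale over the generic point of every
$S\times\{t\}$. Each fibre $\sP_t$ is generically reduced with normalization $P_t$, and
$\sP_t=P_t$ for general $t$. Let $\sR$ be the ramification divisor of
$S\times B\to\proj^2\times B$; its fibres are the $R_t$.

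After a finite base change we may assume that every prime divisor contained in the diagonal locus
of $\sP$ has irreducible general fibre. There are countably many integral combinations of these prime
divisors. For very general $t$, the reflexive sheaf of each of them restricts on $P_t$ to the reflexive
sheaf of its fibre. Fix such a $t$. Then $A_{f_t}$ is the fibre of an effective $\Q$-divisor $\sA$
supported in the diagonal locus, and $p_*\sA=\sR$ by Lemma~\ref{push}.

\smallskip\noindent{\em Step 2: the limit divisor.}
Let $j$ run over the positive integers such that $j\sA$ is integral, and put $\sF_j=\Oh_\sP(j\sA)$.
This sheaf is flat over $B$ and satisfies Serre's condition $S_2$. Its restriction to $\sP_0$ therefore
has no embedded points, and it embeds in the sheaf of rational functions of $P_0$.

Let $A^{(j)}$ be the smallest integral divisor on $P_0$ such that all local sections of $\sF_j$ restrict to
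sections of $\Oh(A^{(j)})$. It is effective, since $1$ is a section of $\sF_j$. It is supported in the
diagonal locus, and $A^{(i)}+A^{(j)}\le A^{(i+j)}$. We claim that
\begin{equation}\label{norm}
p_*A^{(j)}\le jR_0 .
\end{equation}
Let $E\subset S\times\{0\}$ be an irreducible curve and $U\subset S\times B$ an affine open set meeting $E$.
Let $s$ be a general linear combination of generators of $\sF_j$ on the affine set $p^{-1}(U)$. Along every
curve of $P_0$ over $E$, the order of pole of $s|_{P_0}$ equals the coefficient of $A^{(j)}$.
The norm of $s$ has divisor $p_*\divi(s)\ge-j\sR$ on $U$. Its restriction to $S\times\{0\}$ is the norm of
$s|_{P_0}$, because $p$ is \'etale over the generic point of that fibre. Comparing orders along $E$ we
obtain (\ref{norm}).

Next, every component $C$ of $C_{f_0}$ has coefficient at most $j$ in $A^{(j)}$. Indeed, near the image in
$X\times B$ of a general point of $C$ the family has the form $(u,g(u,v,t))$. At the corresponding point of
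$\sP$ the divisor $\sA$ is reduced and $v'-v$ vanishes on it, so $(v'-v)^j\sF_j\subset\Oh_\sP$.
By (\ref{cartier}), $v'-v$ has order one along $C$.

By superadditivity the limit $A=\lim A^{(j)}/j$ exists and $A^{(j)}\le jA$. The divisor $A$ is effective and
supported in the diagonal locus. It satisfies $p_*A\le R_0$, and its coefficients along $C_{f_0}$ are at
most 1.

\smallskip\noindent{\em Step 3: comparison of the squares.}
Let $H$ be an ample divisor on $S$ and $k$ an integer so large that $A+kH$ and $A_{f_t}+kH$ are nef.
Semicontinuity of cohomology, applied to $\sF_j(jkH)$, gives
\[h^0\bigl(P_0,\lfloor jA\rfloor+jkH\bigr)\ge h^0\bigl(\sP_0,\sF_j(jkH)|_{\sP_0}\bigr)
\ge h^0\bigl(P_t,j(A_{f_t}+kH)\bigr).\]
Letting $j\to\infty$ we get $(A+kH)^2\ge(A_{f_t}+kH)^2$, that is,
\[A^2-A_{f_t}^2\ge2k\,(R_0-p_*A)\cdot H .\]
This holds for all large $k$, and $R_0-p_*A$ is effective. Hence $p_*A=R_0$ and $A^2\ge A_{f_t}^2$.
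Since $p_*C_D=n_DD$, the coefficients of $A$ along $C_{f_0}$ must all be equal to 1. Thus $A$ is admissible.
\end{proof}

\section{Estimation of the second Chern class}

We now compare a general projection of $X$ with a cover having simpler singularities. The construction and
the inequality $k\ge m-2$ below are those of \cite[Prop.~3.1]{DL}.

\begin{lem}\label{blow}
Let $X\subset\proj^N$ be a normal surface, $x\in X$ a singular point and $f\colon X\to\proj^2$ a general linear
projection. Let $Y'$ be the blow-up of $\proj^2$ at $y=f(x)$ and $f'\colon X'\to Y'$ its normalization in
$\C(X)$. Then $X'$ is obtained from the normalized blow-up of $X$ at $x$ by blowing up smooth points, and
$\Psi(f)\ge\Psi(f')$.
\end{lem}

\begin{proof}
The fibre $f^{-1}(y)$ is cut out by a general linear space of codimension 2 through $x$. This space misses the
projectivized tangent cone at $x$, so its ideal is a reduction of $\mathfrak m_x$. Outside $x$ it meets $X$
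transversally, in $d-m$ smooth points, where $m\ge2$ is the local degree of $f$ at $x$. The first assertion
follows.

We mark with a prime the objects attached to $f'$. There is a morphism $\rho\colon S'\to S$, composed of $s\ge0$
blow-ups over $x$ and one blow-up at each of the other points of the fibre. The exceptional line of $Y'$ pulls
back to $Z+E_1+\dots+E_{d-m}$, where the $E_i$ are disjoint $(-1)$-curves,
$\mathfrak m_x\Oh_{S'}=\Oh_{S'}(-Z)$ and $Z^2=-m$. Put $k=K_{S'}\cdot Z$. We have
\[R'=\rho^*R+K_{S'/S}-Z-\sum E_i,\qquad c_2(S')=c_2(S)+s+d-m,\qquad c_2(Y')=4 .\]
In particular $K_{S'}\cdot R'=K_S\cdot R-s-k$, and we find
\begin{equation}\label{change}
\rho_*(R'+Z)=R,\qquad R'\cdot Z=k+m,\qquad M(f)-M(f')=2s+k-m .
\end{equation}

We claim that $k\ge m-2$. Let $H$ be a general hyperplane section of $X$ through $x$. Its pull-back to $S'$ is
$H'+Z$, where $H'$ is smooth by Bertini's theorem and $H'\cdot Z=m$. Moving $H$ away from the singular points
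shows that $p_a(H)=p_a(H'+Z)$. By adjunction, the length of $\Oh_{H'}/\Oh_H$ is
\[p_a(H)-p_a(H')=\tfrac12(k+m).\]
The functions on $H$ are constant on the scheme $H'\cap Z$, which has length $m$. So this length is at least
$m-1$, and the claim follows.

Let $G$ be the part of $p'^*Z$ which lies over $(x,x)\in X\times X$. The rest of $p'^*Z$ is disjoint from $G$
and from $A_{f'}$. A general point near $x$ has $m-1$ other points of its fibre near $x$, so $p'_*G=(m-1)Z$.
Using Lemma~\ref{push} we get
\[G^2=G\cdot p'^*Z=-m(m-1),\qquad A_{f'}\cdot G=A_{f'}\cdot p'^*Z=R'\cdot Z=k+m .\]
Let $\omega\colon P'\to P$ be the natural birational morphism and define
\[A=\omega_*\Bigl(A_{f'}+\frac{1}{m-1}\,G\Bigr).\]
This divisor is effective and supported in $\Theta$. Its nonexceptional part is $C_f$, and
$p_*A=\rho_*(R'+Z)=R$. Hence $A$ is admissible, and
\[A_f^2\ge A^2\ge\Bigl(A_{f'}+\frac{1}{m-1}\,G\Bigr)^2=A_{f'}^2+\frac{2k+m}{m-1}.\]
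Together with (\ref{change}) and $k\ge m-2$, this gives
\[\Psi(f)-\Psi(f')\ge2s+k-m+\frac{2k+m}{m-1}\ge\frac{m-2}{m-1}\ge0.\qedhere\]
\end{proof}

\begin{thm}\label{key}
For every cover $f\colon X\to Y$ we have $\Psi(f)\ge0$. In other words, the effective divisor $A_f$ satisfies
\[p_*A_f=R,\qquad c_2(S)-d\,c_2(Y)\le K_S\cdot R+A_f^2 .\]
\end{thm}

\begin{proof}
By Zariski's theorem \cite{Za}, $X$ is resolved by finitely many normalized blow-ups of singular points. We argue
by induction on their number. The smooth case is Lemma~\ref{local}(1).

Suppose $X$ singular, and choose a very ample divisor on $Y$ whose pull-back $L$ to $X$ is very ample. For a general
projection $h\colon Y\to\proj^2$, the cover $f_0=hf$ is given by three sections of $L$. Join this triple to a general
triple of sections by a line. The triples on the line without common zeros define a family of covers $f_t$, whose
general member is a general projection of $X$. For very general $t$, Lemma~\ref{local}(2), Proposition~\ref{semi} and
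Lemma~\ref{blow} give
\[\Psi(f)=\Psi(f_0)\ge\Psi(f_t)\ge\Psi(f_t').\]
The last number is nonnegative by induction.
\end{proof}

\section{Proof of the main theorem}

Let $\varphi\colon S\dashrightarrow T$ be as in Theorem~\ref{main} and let $f\colon X\to T$ be the normalization of
$T$ in $\C(S)$. In this section the minimal resolution of $X$ is called $\bar S$. Since $K_S$ is nef, there is a
morphism $\sigma\colon\bar S\to S$, composed of $s\ge0$ blow-ups. Let $K$ and $H$ be the pull-backs of $K_S$ and $K_T$
to $\bar S$, and put
\[E=K_{\bar S/S},\qquad B=R-E\sim K-H .\]
The divisors $K,H$ are nef, and $B$ is effective by the negativity lemma. We prove slightly more than the inequality
of Theorem~\ref{main}.

\begin{thm}\label{refined}
In the above notation, $\Delta(S)-d\,\Delta(T)\ge\frac23(s+H\cdot B)\ge0$.
\end{thm}

\begin{proof}
A blow-up lowers $2c_1^2-c_2$ by 3, and $K_{\bar S}^2-dK_T^2=(K_{\bar S}+H)\cdot R$. The definition of $M(f)$ then gives
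\[3\bigl(\Delta(S)-d\,\Delta(T)\bigr)=3s+K_{\bar S}\cdot R+2H\cdot R+M(f).\]
Since $K_{\bar S}\cdot R=(K+E)\cdot(B+E)=K\cdot B-H\cdot E-s$, this becomes
\begin{equation}\label{identity}
3\bigl(\Delta(S)-d\,\Delta(T)\bigr)=2s+2H\cdot B+H\cdot E+\Psi(f)+(K\cdot B-A_f^2).
\end{equation}
In view of Theorem~\ref{key}, it remains to show that $A_f^2\le K\cdot B$.

Let $P_1,\dots,P_r$ be resolutions of the connected components of $P$, and let $k_i$ be the degree of $P_i$ over
$\bar S$. Let $\Pi_i$ be the positive part in the Zariski decomposition of the pull-back of $A_f$ to $P_i$. It is
effective, and $A_f^2\le\sum\Pi_i^2$. The divisors $N_i=p_*\Pi_i$ are effective and nef, and their sum $N$ satisfies
$N\le R$. Since $\Pi_i\cdot p^*N_i=N_i^2$, the Hodge index theorem on $P_i$ gives $k_i\Pi_i^2\le N_i^2$.

The divisor $B-N\equiv K-H-N$ has nonpositive degree on the $\sigma$-exceptional curves, and
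$\sigma_*(B-N)=\sigma_*(R-N)\ge0$. Hence $N\le B$ by the negativity lemma. Therefore
\begin{equation}\label{chain}
K\cdot B\ge K\cdot N\ge B\cdot N\ge N^2\ge\sum N_i^2\ge\sum k_i\Pi_i^2\ge\sum\Pi_i^2\ge A_f^2 ,
\end{equation}
as required.
\end{proof}

\begin{proof}[Proof of the equality statement in Theorem~\ref{main}]
We first recall a formula. Let $X$ be a normal flat double cover of a smooth surface $T'$ with $K_{T'}\equiv0$.
By \cite[V.22]{BHPV}, its canonical resolution $\tilde X$ satisfies
\begin{equation}\label{double}
K_{\tilde X}^2-4\chi(\Oh_{\tilde X})=2\Delta(T')+2\sum(m_i-1).
\end{equation}
Here the $m_i\ge1$ are the integral parts of half the multiplicities of the branch curve at the points blown up.
They are all equal to 1 exactly when $X$ has at most rational double points, and then $\tilde X$ is the minimal
resolution. Since $\Delta$ is multiplicative under \'etale covers, equality holds in cases 1 and 2.

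Conversely, assume $K_S^2>0$ and $\Delta(S)=d\,\Delta(T)$. All the terms of (\ref{identity}) vanish. So $\bar S=S$,
$B=R$, $H\cdot R=0$, and equality holds throughout (\ref{chain}).

Suppose $H^2>0$. Since $R^2=K\cdot R\ge0$, the Hodge index theorem gives $R\equiv0$. Hence $R=0$ and $\varphi$ is \'etale.

Suppose $H^2=0$. Then $K\cdot H=0$, so $H\equiv0$ and $R\equiv K$. By (\ref{chain}), the effective divisor $R-N$ is
orthogonal to $K$ and to $N$. It has therefore square zero, and the Hodge index theorem gives $N=R$. Again by
(\ref{chain}), $N_i\cdot N_j=0$ for $i\ne j$. As $N^2>0$, one of the $N_i$, say $N_1$, has positive square. The others
then vanish, and $k_1=1$.

Thus $p_*\Pi_1=R$, and all the curves $C_D$ lie on one component of $P$, of degree one over $S$. This component is
birational to the graph of an automorphism $\tau\ne1$ of $X$ over $T$. It follows that every $n_D$ equals 1 and that
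$\tau$ fixes every $D$ pointwise. There is at least one $D$, because $R^2>0$. Near a general point of $D$ we have
$f(u,v)=(u,v^2)$, so $\tau$ is an involution.

The finite morphism $T'=X/\tau\to T$ is unramified in codimension one, hence \'etale by purity. Finally
$K_{\tilde X}^2\le K_S^2$ and $\Delta(S)=2\Delta(T')$, so (\ref{double}) shows that $X$ has at most rational double points.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{albanese}]
The minimal model $T$ of the Albanese image is of general type, has maximal Albanese dimension and satisfies $q(T)=q$.
By \cite[Cor.~1.4]{DLL}, every such surface has $\Delta(T)\ge2$ if $q=3$ and $\Delta(T)\ge4(q-3)$ if $q\ge4$. Now apply
Theorem~\ref{main}. For the last assertion see Example~\ref{sharp}.
\end{proof}

\section{Surfaces in manifolds with $\Omega^1$ nef}

Theorem~\ref{main} reduces Theorem~\ref{nef} to the case of a birational morphism.

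\begin{prop}\label{birational}
Let $S$ be a smooth projective surface with $K_S$ nef. Let $\alpha\colon S\to W$ be a morphism to a smooth
quasi-projective variety, birational onto its image, with $\alpha^*\Omega^1_W$ nef. Then $c_1^2(S)\ge c_2(S)$, that is,
$K_S^2\ge6\chi(\Oh_S)$.
\end{prop}

For the Albanese map this is proved in \cite[\S4]{DL}, from which we borrow the idea of comparing with the inverse image
of the diagonal of $W$. There the curves along which $\alpha$ ramifies produce an error term, which is removed with the
multiplication maps. Here we have to estimate their contribution.

\begin{proof}
{\em Step 1: the ramification of $\alpha$.}
Let $X$ be the normalization of $\alpha(S)$; then $S\to X$ is the minimal resolution. Embed $W$ in a projective space and
let $L$ be the hyperplane class. Choose a smooth blow-up $S'\to S$ on which the image $Q$ of
$\alpha^*\Omega^1_W\to\Omega^1_{S'}$ is locally free. The bundle $Q$ is nef, so $c_1(Q)$ is nef and
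$c_1^2(Q)-c_2(Q)\ge0$.

We have $K_{S'}=c_1(Q)+J$ with $J$ effective. In this proof $D$ runs over the components of $J$ not contracted by $\alpha$,
and $n_D$ is the multiplicity of $D$ in $J$. Intersection numbers with $D$ are computed on $S'$. Then
\begin{equation}\label{KL}
K_S\cdot L=c_1(Q)\cdot L+\sum n_D\,D\cdot L .
\end{equation}
Put $e=n_D+1$. At all but finitely many points of $D$ there are local coordinates on $S$ and $W$ such that $D=\{t=0\}$ and
\begin{equation}\label{normal}
\alpha(x,t)=\bigl(x,\,t^e,\,w(x,t)\bigr),\qquad w=O(t^{e+1}),
\end{equation}
with $w$ vector valued. Along $D$, the subbundle $Q^\vee\subset T_W$ is the plane of the first two coordinates. Since
$\alpha$ is birational, for each $e$-th root of unity $\zeta\ne1$ we can write
\begin{equation}\label{puiseux}
w(x,\zeta t)-w(x,t)=t^{\nu_\zeta}\,\gamma_\zeta(x)+O(t^{\nu_\zeta+1}).
\end{equation}
After discarding finitely many more points of $D$, the vector $\gamma_\zeta(x)$ is nowhere zero.

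\smallskip\noindent{\em Step 2: a general projection.}
Let $h$ be a general linear projection to $\proj^2$ and $f\colon X\to\proj^2$ the induced cover, of degree $L^2$. Then
$M(f)=c_1^2(S)-c_2(S)+3K_S\cdot L+3L^2$. By Theorem~\ref{key} it suffices to prove, for $A=A_f$, that
\begin{equation}\label{goal}
-A^2\ge3K_S\cdot L+3L^2 .
\end{equation}

The ramification divisor of $S'\to\proj^2$ is $J+\Gamma$, where $\Gamma\equiv c_1(Q)+3L$ is the degeneracy locus of
$f^*\Omega^1_{\proj^2}\to Q$. Equivalently, $\Gamma$ is the degeneracy locus of three general sections of a globally
generated bundle of rank 3, the extension of $L$ by $Q\otimes L$ spanned by the first jets of linear forms. By Bertini's
theorem $\Gamma$ is smooth, meets the support of $J$ transversally and avoids any prescribed finite set. Moreover the
cokernel of $f^*\Omega^1_{\proj^2}\to Q$ is a line bundle $\Lambda$ on $\Gamma$. The corresponding curve in $\proj(Q)$ is
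the zero scheme of $f^*\Omega^1_{\proj^2}\to\Oh(\xi)$, so
\begin{equation}\label{Lambda}
\deg\Lambda=\xi\cdot(\xi^2+3L\cdot\xi+3L^2)\ge3c_1(Q)\cdot L+3L^2 .
\end{equation}

Let $I$ be the finite set $\Gamma\cap\bigcup D$. Near $I$ the surfaces $S'$, $S$ and $X$ coincide, and (\ref{normal}) and
(\ref{puiseux}) hold. By generality $dh$ kills no tangent line of the curves $\alpha(D)$. So at each $y\in I$ some
coordinate $u$ of $f$ has $u_x\ne0$, and $(u,t)$ are local coordinates on $S$. By (\ref{cartier}),
\begin{equation}\label{Aloc}
A=\divi(t'-t)\quad\hbox{near the points over }(y,y).
\end{equation}

\smallskip\noindent{\em Step 3: the diagonal of $W$.}
Since $\alpha$ is birational, no component of $P$ is mapped into the diagonal of $W\times W$. Choose a resolution of $P$ on
which the ideal of this diagonal becomes $\Oh(-F)$, where $F=\sum z_iC_i$ with $z_i>0$ and the $C_i$ smooth. On $C_i$ the
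bundle $\Oh(-F)$ is a quotient of $\Omega^1_W$, so
\[F\cdot C_i\le0 .\]
Concretely, let $\delta$ be the difference, in local coordinates of $W$, between the images of the second and the first point
of a pair. Then the subbundle $\Oh(F)|_{C_i}\subset T_W$ is spanned by $\delta$ divided by a local equation of $F$.

The pull-back of $A$ has the form $\sum a_iC_i$ with $a_i\ge0$. Put $\lambda_i=a_i/z_i$, so that $\lambda_iF-A$ does not
contain $C_i$. Let $b_i$ be the part of $(\lambda_iF-A)\cdot C_i$ concentrated over $I$. For $i\ne j$ let $c_{ij}\ge0$ be the
part of $C_i\cdot C_j$ not lying over $I$. Multiply the identity
$-A\cdot C_i=(\lambda_iF-A)\cdot C_i-\lambda_iF\cdot C_i$ by $a_i$ and sum over $i$. We get
\begin{equation}\label{squares}
-A^2=\sum_{i<j}z_iz_j(\lambda_i-\lambda_j)^2c_{ij}+\sum_i\theta_i,\qquad
\theta_i=a_i(b_i-\lambda_iF\cdot C_i).
\end{equation}

\smallskip\noindent{\em Step 4: estimation of the $\theta_i$.}
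We may assume $a_i>0$. There are three cases.

(a) $C_i$ is contracted in $X$. If it does not lie over $I$, then $b_i=0$ and $\theta_i\ge0$. If it lies over $I$, then it is
already contracted in $P$, and $\theta_i=-a_iA\cdot C_i=0$.

(b) $C_i$ is a component of $C_f$ over $\Gamma$. These curves are mapped isomorphically onto the components of $\Gamma$.
At their general points $\alpha$ is an immersion, so $a_i=z_i=1$ and $\Oh(F)|_{C_i}$ is the kernel of $df$. Hence the sum of the
numbers $-F\cdot C_i$ is $\deg\Lambda$.

By (\ref{Aloc}), the contribution of $y\in\Gamma\cap D$ to $b_i$ is the order at $y$ of the restriction of $\delta/(t'-t)$ to
$C_i$. This restriction is the derivative $\alpha_t-(u_t/u_x)\alpha_x$ of $\alpha$ along the level curves of $u$. By
(\ref{normal}), both $\alpha_t$ and $u_t$ are divisible by $t^{n_D}$. So the curves of type (b) contribute at least
\[\deg\Lambda+\sum n_D\,\Gamma\cdot D .\]

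(c) $C_i$ is a component of $C_D$. Then $a_i=1$; put $\nu=z_i$. At a general point of $C_i$ we use $(x,t)$ as coordinates and write
\[\delta=(x'-x,\ t'^e-t^e,\ \delta_w),\qquad\delta_w=w(x',t')-w(x,t).\]
Here $h$ is a local isomorphism on the plane of the first two coordinates, and it takes the same value at the two points.
Hence the first two entries of $\delta$ are $O(|\delta_w|)$. So $\delta_w$ has order exactly $\nu$ in $t$, and $\nu>e$ by
(\ref{normal}). It follows that
\[x'=x+O(t^\nu),\qquad t'=\zeta t+O(t^{\nu-e+1})\]
for some $e$-th root of unity $\zeta$. Thus $w(x',t')-w(x,\zeta t)=O(t^{\nu+1})$. Consequently $\zeta\ne1$, $\nu=\nu_\zeta$, and
\[\frac{\delta}{(t'-t)^\nu}\Big|_{C_i}=\frac{\gamma_\zeta(x)}{(\zeta-1)^\nu}\quad\hbox{in }T_W/Q^\vee .\]

Consider this equality near a point of $C_i$ over $I$. The right side is holomorphic and nonzero. The left side comes from a
meromorphic section of $\Oh(F)|_{C_i}$ whose order is, by (\ref{Aloc}), the local intersection number of $F-\nu A$ with $C_i$.
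So the nonzero map $\Oh(F)|_{C_i}\to T_W/Q^\vee$ has exactly $-\nu b_i$ zeros over $I$. Its saturated image therefore has degree at
least $F\cdot C_i-\nu b_i$.

The inverse image of this line bundle in $T_W$ is a subbundle, so it has degree $\le0$ by the nefness of $\Omega^1_W$. Hence
$F\cdot C_i-\nu b_i\le\deg Q|_{C_i}$, and
\[\theta_i\ge-\frac1\nu\deg Q|_{C_i}\ge-\deg Q|_{C_i}.\]
Since $p_*C_D=n_DD$, the curves of type (c) contribute at least $-\sum n_D\,c_1(Q)\cdot D$.

\smallskip
We insert these estimates in (\ref{squares}) and use (\ref{Lambda}) and $\Gamma\equiv c_1(Q)+3L$. The result is
\[-A^2\ge3c_1(Q)\cdot L+3L^2+3\sum n_D\,D\cdot L,\]
which by (\ref{KL}) is (\ref{goal}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{nef}]
The restriction of $\Omega^1_W$ to $\alpha(S)$ is nef, so $\alpha(S)$ contains no rational curves. Hence $K_T$ is nef,
$\chi(\Oh_T)\ge0$, and the map $T\dashrightarrow\alpha(S)$ is a morphism. Proposition~\ref{birational} gives
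$K_T^2\ge6\chi(\Oh_T)$, and then Theorem~\ref{main} gives
\[\Delta(S)\ge d\,\Delta(T)\ge2d\,\chi(\Oh_T)\ge0 .\]

If $\Delta(S)=0$, then $\chi(\Oh_T)=0$ and equality holds in Theorem~\ref{main}. As $T$ is not of general type, we are in case 2.
The surface $T'$ has $K_{T'}\equiv0$ and $\chi(\Oh_{T'})=0$, so it is abelian or bielliptic. The branch curve of $X\to T'$ is nef
and big, hence ample, because $T'$ has no curves of negative square. Thus $X$ is the canonical model of $S$.
The converse follows from (\ref{double}).
\end{proof}

\section{Examples, remarks and open problems}

\begin{ex}
{\em The constant 4.} The invariant $K^2-\lambda\chi$ satisfies the inequality of Theorem~\ref{main} for all $S,T,\varphi$ if and
only if $0\le\lambda\le4$. Indeed, in the notation of Section~4 we have $K_S^2-dK_T^2=(K+H)\cdot B\ge0$. This is the case
$\lambda=0$, and the whole interval follows by convexity. Double covers of abelian surfaces exclude $\lambda>4$. The map from an
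abelian surface to its Kummer surface excludes $\lambda<0$.

The hypothesis that $K_T$ is nef cannot be dropped either: $\Delta(\proj^2)=5$, and every surface has maps of arbitrarily large
degree to $\proj^2$.
\end{ex}

\begin{ex}\label{sharp}
{\em Covers of a product.} Let $B_1,B_2$ be curves of genera $2$ and $q-2\ge2$ and let $T=B_1\times B_2$, so that
$\Delta(T)=4(q-3)$. Let $G$ be an alternating group on at least five letters. It is generated by two elements, so there are
connected \'etale $G$-covers $\tilde B_i\to B_i$. The quotient $S=(\tilde B_1\times\tilde B_2)/G$ by the diagonal action is \'etale
over $T$ of degree $d=|G|$, and $q(S)=q$.

Since $G$ is perfect, $H_1(S,\Z)\to H_1(T,\Z)$ is onto, and so $\Alb(S)=\Alb(T)$. The Albanese map of $S$ therefore has degree $d$,
and $\Delta(S)=4d(q-3)$.
\end{ex}

\begin{ex}
{\em Higher dimension.} In dimension $n$ the Severi inequality reads $\vol\ge2\,n!\,\chi(\omega)$ (\cite{Ba}, \cite{Zh}). We show
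that for $n\ge3$ no invariant $\vol-\lambda\chi(\omega)$ with $\lambda>0$ satisfies the analogue of Theorem~\ref{main}, even among
varieties of general type and maximal Albanese dimension.

Let $V$ be an abelian threefold. Let $\tau$ be the involution of $V\times\proj^5$ which changes the signs of three homogeneous
coordinates; its fixed locus has dimension 5. Let $X$ be the intersection of the pull-backs of five general, sufficiently ample
divisors on the quotient. Then $X$ is a smooth threefold with ample canonical bundle, on which $\tau$ has $k>0$ isolated fixed
points. The quotient $Y=X/\tau$ has terminal singularities and is generically finite over $V$.

We have $\vol(X)=2\vol(Y)$. On the other hand, the holomorphic Lefschetz formula gives
$\chi(\omega_X)=2\chi(\omega_Y)+k/8$. For $n>3$, multiply $X$ and $Y$ by curves of genus 2.
\end{ex}

\begin{rem}
Theorem~\ref{main} also constrains regular surfaces. A minimal surface with a map of degree $d$ onto a K3 surface satisfies
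$K^2\ge4\chi-8d$. A minimal surface with $K^2<4\chi$ dominates no minimal nonruled surface with $K^2\ge4\chi$. Finally, if
$\Delta(T)>0$, every dominant map $S\dashrightarrow T$ has degree at most $\Delta(S)/\Delta(T)$.
\end{rem}

Our proof uses resolution by normalized blow-ups of points, which is special to surfaces. We do not know the answer to the
following question.

\begin{problem}
Let $X$ be a smooth projective $n$-fold with a generically finite morphism to a manifold with nef cotangent bundle. Is it true that
$\vol(X)\ge2\,n!\,\chi(\omega_X)$?
\end{problem}

\end{document}
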